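\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Pj}{\mathbb P}
\newcommand{\Rep}{\mathbf R}
\newcommand{\om}{\omega}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Card}{Card}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\supp}{supp}

\title{Sharp speed of approximation of Lyapunov exponents by repelling cycles on $\Pj^k$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Berteloot, Dupont and Molino proved that the Lyapunov exponents of an endomorphism of $\Pj^k$ of degree $d\ge2$ are approximated by averages over the repelling cycles of period $n$. We show that, for the sum of the exponents, the error is at most $d^{-n}$ times a power of $n$, for every endomorphism. The periodic points equidistribute at the same speed, and only $O(n^{5k+2}d^{(k-1)n})$ of them are not repelling. These exponential orders are optimal. For partial sums of exponents, we reduce the error to the one in Kingman's theorem, and show that it can be as large as $n^{-1/2}$.
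\end{abstract}

\section{Introduction and results}

A rational map of degree $d\ge2$ has only finitely many non-repelling cycles, by a classical argument of Fatou. Moreover, by a theorem of Okuyama \cite{O1}, the average of the exponents of its repelling points of period $n$ tends to the Lyapunov exponent of the equilibrium measure with speed $O(nd^{-n})$. In higher dimension non-repelling cycles may abound, and the critical set is no longer finite. We show in this paper that the speed $d^{-n}$ nevertheless persists, up to a power of $n$.

Let $f$ be a holomorphic endomorphism of $\Pj^k$ of algebraic degree $d\ge2$. Let $\mu$ be its equilibrium measure and $\chi_1\le\dots\le\chi_k$ the Lyapunov exponents of $\mu$. We set $\Sigma_s:=\chi_{k-s+1}+\dots+\chi_k$, and denote by $\Rep_n$ the set of repelling fixed points of $f^n$. Berteloot, Dupont and Molino \cite[Theorem 1.5]{BDM} deduced from their normalization theorem that
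\begin{equation}\label{bdm}
\lim_{n\to\infty}\ \frac1{d^{kn}}\sum_{p\in\Rep_n}\frac1n\log\Big\|\bigwedge\nolimits^s d_pf^n\Big\|=\Sigma_s\qquad(1\le s\le k).
\end{equation}
Their proof gives no speed. The case $s=k$ is the one used in bifurcation theory, and for it we obtain the following.

\begin{thm}\label{lyap}
There is a constant $C=C(f)$ such that for all $n\ge1$,
\[
\Big|\frac1{d^{kn}}\sum_{p\in\Rep_n}\frac1n\log|\Jac f^n(p)|-(\chi_1+\dots+\chi_k)\Big|\le C\,\frac{n^{5k+3}}{d^{n}} .
\]
If $k\ge2$, the same holds for the repelling points of exact period $n$.
\end{thm}

For $k=1$ the estimates of \cite{O1} and of Gauthier--Okuyama--Vigny \cite{GOV} have a better power of $n$. For $k\ge2$ we know of no earlier speed in (\ref{bdm}). The same proof gives the distribution of the periodic points.

\begin{thm}\label{equi}
There is a constant $C=C(f)$ such that for all $n\ge1$:
\begin{enumerate}
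\item $f^n$ has at most $Cn^{5k+2}d^{(k-1)n}$ non-repelling fixed points, counted with multiplicity;
\item for every function $\varphi$ of class $\mathcal C^2$ on $\Pj^k$,
\[
\Big|\frac1{d^{kn}}\sum_{p\in\Rep_n}\varphi(p)-\int\varphi\,d\mu\Big|\le C\,\frac{n^{5k+2}}{d^{n}}\,\|\varphi\|_{\mathcal C^2}.
\]
\end{enumerate}
\end{thm}

By the first point, the second one also holds for the set of all fixed points of $f^n$, with or without multiplicities. Interpolation gives the speed $(n^{5k+2}d^{-n})^{\alpha/2}$ for $\mathcal C^\alpha$ functions, $0<\alpha\le2$.

The equidistribution itself is due to Lyubich for $k=1$ and to Briend--Duval \cite{BD} in general. The closest earlier work is that of De Th\'elin, Dinh and Kaufmann \cite{DDK}. They obtain a speed $\xi^n$, and the bound $O(\xi^nd^{kn})$ for the non-repelling points, where $\xi<1$ depends on the H\"older exponent of the Green function of $f$. Their introduction reviews the results known over number fields. For $k=1$, Gauthier and Vigny \cite{GV} obtain the speed $(nd^{-n})^{1/2}$ for Lipschitz functions. For $k=1$ and $\mathcal C^2$ functions, Okuyama \cite{O2} obtains $O(\eta^nd^{-n})$ for every $\eta>1$, under a version of the ``hypothesis H'' which is known for unicritical polynomials. Theorem \ref{equi} removes this hypothesis and replaces $\eta^n$ by a power of $n$.

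We also quantify (\ref{bdm}) for the other values of $s$.

\begin{thm}\label{partial}
There is a constant $C=C(f)$ such that for $1\le s\le k$ and $n\ge2$,
\[
\Big|\frac1{d^{kn}}\sum_{p\in\Rep_n}\frac1n\log\Big\|\bigwedge\nolimits^s d_pf^n\Big\|-\frac1n\int\log\Big\|\bigwedge\nolimits^s df^n\Big\|\,d\mu\Big|\le C\,\frac{\log n}{n}.
\]
\end{thm}

The second term tends to $\Sigma_s$ by the theorems of Kingman and Oseledec, so this contains (\ref{bdm}). The next examples show that $d^{-n}$ is the right exponential order, that a loss in $n$ cannot be avoided in Theorem \ref{equi}(2), and that Theorem \ref{lyap} fails for $s<k$.

\begin{prop}\label{sharp}
Let $k\ge1$ and $d\ge2$. Each of the following properties holds for some endomorphism of $\Pj^k$ of degree $d$.
\begin{enumerate}
\item For all $n$, the error in Theorem \ref{lyap} is at least $(k\log d)\,d^{-n}$, and $f^n$ has at least $d^{(k-1)n}$ non-repelling fixed points.
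\item For some smooth $\varphi$ and some $\gamma>0$, the error in Theorem \ref{equi}(2) is at least $\gamma\frac n{\log n}d^{-n}$ for infinitely many $n$.
\item For every $s<k$, the error in (\ref{bdm}) is equivalent to $\gamma_s n^{-1/2}$, with $\gamma_s>0$.
\end{enumerate}
\end{prop}

We do not determine the best power of $n$, nor a general speed in Kingman's theorem for $s<k$. Unlike \cite{DDK}, we do not study whether the repelling points lie in the support of $\mu$.

Let us describe the proof. We compose $f^n$ with a random automorphism which is exponentially close to the identity. Pluripotential theory on the space of automorphisms, in the spirit of Dinh--Sibony \cite{DS1}, shows that the fixed points of the new map equidistribute with speed $nd^{-n}$. They come from repelling fixed points of $f^n$, unless they are \emph{weak}, meaning that one of their multipliers is almost in the closed unit disc.

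The main task is to count the weak points. A further perturbation gives each of them a stable curve. Fatou's argument, combined with Przytycki's shrinking neighbourhoods \cite{P}, forces this curve to meet a fixed hypersurface of degree $O(n^3)$. Orbits starting from a hypersurface are then counted with Lelong's inequality, as in Gromov's entropy bound \cite{G}. To lose only a power of $n$, we measure distances logarithmically, so that distinct preimages of a point remain uniformly separated even near the critical set.

\section{Generalities}

\subsection{Notations and classical facts}\label{facts}

We write $D:=d^n$, so that $f^n$ has $\delta_n:=1+D+\dots+D^k$ fixed points counted with multiplicity. We normalize $dd^c$ so that the Fubini--Study form $\om=dd^c\log\|z\|$ satisfies $\int\om^k=1$. Norms, Jacobians and $\dist$ refer to this metric. A \emph{chart centred at $p$} is the image of the standard affine chart by a unitary map sending the origin to $p$. The automorphisms of $\Pj^k$ form an open subset of the projective space $\Pj^N$ of matrices, $N=k^2+2k$, whose Fubini--Study form is denoted by $\Omega$.

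The letter $C$ denotes constants which depend only on $f$ and on the fixed parameters ($b$, $B$, \dots) of the statement at hand. We always assume $n$ large in terms of the same data. For bounded $n$ the theorems are trivial.

Recall that $\mu=T^k$, where $T=\om+dd^cg$ is positive, $g$ is continuous and $f^*T=dT$. Moreover $\Sigma_k=\int\log|\Jac f|\,d\mu>0$ by \cite{BD}. We use the following results.
\begin{enumerate}
\item[(F1)] If $v$ is quasi-plurisubharmonic on $\Pj^k$, then $e^{\alpha|v|}\in L^1(\mu)$ for some $\alpha>0$, and the variance of $\sum_{j<m}v\circ f^j$ with respect to $\mu$ is $O(m)$ (\cite{DNS}, see also \cite{DS2}).
\item[(F2)] (Skoda) There are $\alpha,C>0$ such that $\int e^{\alpha|w|}\Omega^N\le C$ for all $\Omega$-psh functions $w$ on $\Pj^N$ with zero mean.
\item[(F3)] (Comparison principle \cite{BT}) If $w,w'$ are continuous on a closed ball of $\C^k$, psh inside, and $w\ge w'$ on the boundary, then $\int_{\{w<w'\}}(dd^cw')^k\le\int_{\{w<w'\}}(dd^cw)^k$.
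\item[(F4)] (Lelong) An analytic subset of pure dimension $l$ of a Euclidean ball of radius $c$, passing through the centre, has volume at least $\pi^lc^{2l}/l!$, whatever the ambient dimension.
\item[(F5)] (Landau) There is an absolute bound for $|h'(0)|$ when $h$ is holomorphic on the unit disc, omits $0$ and $1$, and satisfies $|h(0)|\le1$.
\end{enumerate}
We use B\'ezout's theorem as an upper bound for the number of \emph{isolated} solutions of a polynomial system.

\subsection{Perturbed iterates and simple fixed points}

An \emph{$\varepsilon$-chain} is a sequence of maps $g_j=f\circ\sigma_j$, $j\in\Z$, where the $\sigma_j$ are automorphisms with $\dist(\sigma_j,\Id)\le\varepsilon$. By the chain rule, there is $M=M(f)\ge2$ such that any composition $G$ of $j\le n+1$ consecutive maps of an $\varepsilon$-chain with $\varepsilon\le M^{-n}$ has the following properties.
\begin{enumerate}
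\item[(P1)] In charts centred at $x$ and $G(x)$, the map $G$ sends the ball of radius $M^{-n}$ into the unit ball, and its first two derivatives are bounded there by $M^n$.
\item[(P2)] $\dist(G(x),f^j(x))\le M^n\varepsilon$, and $\big|\,\|dG(v)\|-\|df^j(v)\|\,\big|\le M^n\varepsilon\|v\|$ for all tangent vectors $v$.
\end{enumerate}
When $j=n$ we call $G$ a \emph{perturbed iterate}, and we set $\theta:=\om+G^*\om$. This form is cohomologous to $(1+D)\om$, and (P2) gives
\begin{equation}\label{theta}
\theta\le3\,(\om+(f^n)^*\om).
\end{equation}
A fixed point $p$ of $G$ is \emph{$b$-simple} if $|\det(d_pG-\Id)|\ge e^{-bn}$. The next lemma detects such points with a Monge--Amp\`ere measure.

\begin{lem}\label{mass}
Let $b>0$, let $b'$ be large enough in terms of $b$ and $f$, and let $G$ be a perturbed iterate. For each $b$-simple fixed point $p$, let $B_p$ be the ball of radius $e^{-b'n}$ in a chart centred at $p$. These balls are disjoint. Moreover, there is a smooth function $u$ on $\Pj^k$ such that
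\[
-Cn\le u\le0,\qquad S:=\theta+dd^cu\ge0,\qquad \int_{B_p}S^k\ge2^{-k}\ \text{ for all such }p.
\]
\end{lem}

\begin{proof}
By (P1), the singular values of $d_pG-\Id$ are at least $e^{-bn}(2M^n)^{1-k}$. Taylor's formula then gives $b_1=b_1(b,f)$ such that, in a chart centred at $p$,
\[
e^{-b_1n}|x|\le|G(x)-x|\le e^{b_1n}|x|\qquad\text{for }|x|\le e^{-b_1n}.
\]
So the balls are disjoint if $b'\ge b_1+1$. Put $\rho:=e^{-b'n}$ and $\varepsilon:=\rho\, e^{-(4b_1+1)n}$. Let $\tilde G$ be a lift of $G$ to $\C^{k+1}$, and define
\[
u:=\frac12\log\frac{\psi+\varepsilon^2}2,\qquad\psi:=\frac{\|z\wedge\tilde G(z)\|^2}{\|z\|^2\|\tilde G(z)\|^2}\in[0,1].
\]
The function $u+\log\|z\|+\log\|\tilde G\|$ is psh, hence $S\ge0$.

On $B_p$ we have $S=dd^cw$, with $w:=u+\frac12\log(1+|x|^2)+\frac12\log(1+|G(x)|^2)$, and $\sqrt\psi$ is comparable to $|G(x)-x|$. Hence, for an absolute constant $C_0>0$,
\[
w\ge\log\rho-b_1n-C_0\ \text{ if }|x|=\rho,\qquad w\le\log\varepsilon+b_1n+C_0\ \text{ if }|x|\le\varepsilon.
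\]
Let $w':=\frac12\max(\log|x|,\log\varepsilon)+\frac12\log\rho-b_1n-2C_0$. Then $w>w'$ for $|x|=\rho$, and $w'-w\ge n/2-3C_0>0$ for $|x|\le\varepsilon$. The measure $(dd^cw')^k$ has mass $2^{-k}$ and is carried by $\{|x|=\varepsilon\}$. We conclude by (F3).
\end{proof}

\subsection{A logarithmic distance}\label{logd}

Let $P_1,\dots,P_K$ be non-constant polynomials on $\C^k\subset\Pj^k$, the first $k$ of which are the coordinates. We set
\[
X:=\{x\in\C^k:\ P_1(x)\cdots P_K(x)\ne0\},\qquad X_t:=\{x\in X:\ \big|\log|P_i(x)|\big|\le t\ \text{ for all }i\}.
\]
The map $\Log:=(\log P_1,\dots,\log P_K)$ is a proper embedding of $X$ in $(\C/2\pi i\Z)^K$. Let $\varrho(x,x')$ be the flat distance between $\Log x$ and $\Log x'$. The following lemma is proved in the appendix.

\begin{lem}\label{sep}
The polynomials $P_i$ and a constant $0<c<1/10$ can be chosen so that $\varrho(x,x')\ge10c$ whenever $x,x'\in X$ are distinct and $f(x)=f(x')$.
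\end{lem}

We fix such a choice. On $X_t$ we have $|P_i|\ge e^{-t}$ and the coordinates are bounded by $e^t$. So there is a constant $C_1>0$ such that, for $t\ge1$,
\begin{equation}\label{lip}
x\in X_t,\ \ \dist(x,x')\le e^{-C_1t}\quad\Longrightarrow\quad x'\in X,\ \ \varrho(x,x')\le e^{C_1t}\dist(x,x').
\end{equation}
Let $Q$ be the product of $z_0$ and of the homogenizations of the $P_i$, and let $q:=|Q(z)|/\|z\|^{\deg Q}$. Outside $X_t$, either some $|P_i|$ is less than $e^{-t}$, or $|z_0|/\|z\|$ is exponentially small in $t$. Hence there is $0<\gamma\le1$ such that
\begin{equation}\label{loj}
q\le Ce^{-\gamma t}\ \text{ on }\Pj^k\setminus X_t,\qquad\int q^{-\gamma}\om^k<\infty .
\end{equation}

\section{Counting weak fixed points}

This section is devoted to the following estimate.

\begin{prop}\label{weak}
There is $a=a(f)>0$ with the following property. Call a fixed point \emph{weak} if its differential has an eigenvalue of modulus at most $1+e^{-an}$. Then, for every $b>0$ and every automorphism $\tau$ with $\dist(\tau,\Id)\le e^{-an}$, the map $f^n\circ\tau$ has at most $Cn^{5k+2}D^{k-1}$ weak $b$-simple fixed points.
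\end{prop}

We fix $A>0$ such that $\gamma^2A\ge4k\log M$, and we set $a:=\log M+C_1A+1$. By (\ref{lip}), for any fixed constant $C$ and $n$ large,
\begin{equation}\label{close}
x\in X_{An+1},\ \ \dist(x,x')\le CM^ne^{-an}\quad\Longrightarrow\quad x'\in X,\ \ \varrho(x,x')\le c/4 .
\end{equation}

\subsection{Fixed points near the boundary of $X$}

\begin{lem}\label{bord}
A perturbed iterate has at most $CnD^{k-1}$ $b$-simple fixed points outside $X_{An}$.
\end{lem}

\begin{proof}
Let $t:=e^{-\gamma An/2}$ and $\chi:=\log(q^2+2t^2)-\log(q^2+t^2)$. This is the difference of two smooth functions whose $dd^c$ is at least $-C\om$, and $0\le\chi\le(t/q)^\gamma$. By (P1), (\ref{loj}) and the choice of $A$, we have $\int\chi\,\theta^k\le CM^{2kn}t^\gamma\le C$.

Apply Lemma \ref{mass} with $b'$ large. If $p\notin X_{An}$, then $q\le2t$ on $B_p$, so $\chi\ge\log\frac65$ there. The number of points to be counted is thus at most a constant times
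\[
\int\chi\,S^k=\int\chi\,\theta^k+\sum_{i=0}^{k-1}\int u\,dd^c\chi\wedge S^i\wedge\theta^{k-1-i}.
\]
The form $dd^c\chi$ is the difference of two positive closed forms of bounded mass. Each term of the last sum is therefore at most $C\|u\|_\infty(1+D)^{k-1}$.
\end{proof}

\subsection{Weak cycles are shadowed by a hypersurface}

Let $\eta:=2\pi/\lceil C_2n\rceil$, where $C_2$ is a large constant to be fixed below. Let $Y$ be the union of $\Pj^k\setminus X$, of the set of critical values of $f$, and of the hypersurfaces
\[
\{P_i=e^\zeta\},\qquad1\le i\le K,\quad\zeta\in\eta(\Z+i\Z),\quad|\mathrm{Re}\,\zeta|\le An+2 .
\]
There are $O(n^3)$ values $e^\zeta$. Hence $Y$ and $Z:=f(Y)$ are hypersurfaces of degree $O(n^3)$. We set $\kappa:=e^{-an}/n$, and denote by $\Delta(r)$ the disc of radius $r$.

\begin{lem}\label{landau}
Let $C_2$ be large enough, and let $\phi:\Delta(r)\to\Pj^k\setminus Y$ be holomorphic with $\phi(0)\in X_{An}$. Then $r\,|(\Log\circ\,\phi)'(0)|\le C$, and $\varrho(\phi(z),\phi(0))\le c/4$ for $|z|\le re^{-\kappa}$.
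\end{lem}

\begin{proof}
Take $r=1$, and let $h$ be a holomorphic logarithm of $P_i\circ\phi$. If $|\mathrm{Re}\,h(z)|\le An+1$, then $h$ omits two lattice points $\zeta$ and $\zeta+\eta$ with $|h(z)-\zeta|\le\eta$. Applying (F5) to $(h-\zeta)/\eta$, composed with an automorphism of the disc, we get $(1-|z|^2)|h'(z)|\le C_3\eta$, where $C_3$ is absolute. Integrating along a radius gives
\[
|h(z)-h(0)|\le C_3\eta\log\frac2{1-|z|},
\]
as long as the right-hand side is less than $1$. For $|z|\le e^{-\kappa}$ the logarithm is at most $(a+1)n$. It remains to take $C_2$ large.
\end{proof}

For $l=1,2$, let $W_l$ be the set of points $x$ for which there is $y\in Z$ such that
\[
f^j(x)\in X_{An+lc},\qquad f^j(y)\in X,\qquad\varrho(f^j(x),f^j(y))\le lc\qquad(0\le j\le n).
\]
Let $\tau$ be as in Proposition \ref{weak}. We consider the chain defined by $g_j:=f\circ\tau$ if $n$ divides $j$, and $g_j:=f$ otherwise. A fixed point $p$ of $f^n\circ\tau$ gives an $n$-periodic sequence $(p_j)_{j\in\Z}$ with $p_0=p$ and $p_{j+1}=g_j(p_j)$.

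\begin{lem}\label{fatou}
If $p$ is weak and all the $p_j$ lie in $X_{An}$, then some $p_j$ lies in $W_1$.
\end{lem}

\begin{proof}
Let $\sigma$ be the homothety of ratio $1-3e^{-an}$ in a chart centred at $p$. Put $g'_j:=f\circ\tau\circ\sigma$ if $n$ divides $j$, and $g'_j:=f$ otherwise. This is a $Ce^{-an}$-chain, and $g'_j(p_j)=p_{j+1}$. We claim that there are $s\in\Z$ and points $(y_j)_{j\ge s}$ such that
\begin{equation}\label{claim}
y_s\in Y,\qquad y_{j+1}=g'_j(y_j),\qquad\varrho(y_j,p_j)\le c/4\ \text{ for }j>s .
\end{equation}
This implies the lemma. Indeed, let $y:=f(y_s)\in Z$ and $0\le j\le n$. By (P2) and (\ref{close}), the points $f^j(y)$ and $f^j(p_{s+1})$ are within $\varrho$-distance $c/4$ of $y_{s+1+j}$ and $p_{s+1+j}$ respectively. Hence $p_{s+1}\in W_1$.

If some $p_s$ lies in $Y$, we take $y_j=p_j$. Otherwise each $g'_j$ is invertible near $p_j$. Let $H:=f^n\circ\tau\circ\sigma$, let $\lambda$ be an eigenvalue of $d_pH$ of smallest modulus, and let $v$ be an associated eigenvector. Since $p$ is weak, $0<|\lambda|\le1-2e^{-an}$, and therefore
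\begin{equation}\label{contr}
|\lambda|\,e^{n\kappa}<1 .
\end{equation}
There is a holomorphic germ $\phi_0$ such that $\phi_0(0)=p$, $\phi_0'(0)=v$ and $H\circ\phi_0(z)=\phi_0(\lambda z)$. This is Poincar\'e's theorem. As in \cite{BDM}, one can obtain $\phi_0$ as the limit of $H^{-m}(\lambda^mzv)$: in a suitable norm, $H^{-1}$ is $\ell$-Lipschitz near $p$ with $\ell|\lambda|^2<1$, and the successive differences are $O((\ell|\lambda|^2)^m)$.

Define germs $\phi_j$, $j\in\Z$, by $\phi_j(0)=p_j$ and $\phi_{j+1}=g'_j\circ\phi_j$. They satisfy $\phi_j'(0)\ne0$ and $\phi_{j+n}(z)=\phi_j(\lambda z)$. Let $r_j:=e^{j\kappa}$, and say that $j$ is \emph{free} if $\phi_j$ extends to a holomorphic map $\Delta(r_j)\to\Pj^k\setminus Y$. By (\ref{contr}), all large $j$ are free. Again by (\ref{contr}), $r_j\|\phi_j'(0)\|\to\infty$ as $j\to-\infty$. So, by Lemma \ref{landau}, some indices are not free. Let $s$ be the largest one.

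The disc $\phi_{s+1}(\Delta(r_{s+1}))$ avoids the critical values of $g'_s$, which are those of $f$. By lifting, $\phi_s$ extends to $\Delta(r_{s+1})$. As $s$ is not free, there is $z_0\in\Delta(r_s)$ with $\phi_s(z_0)\in Y$. We set $y_j:=\phi_j(z_0)$ for $j\ge s$. Every $j>s$ is free and satisfies $|z_0|\le r_je^{-\kappa}$. Hence Lemma \ref{landau} gives (\ref{claim}).
\end{proof}

\subsection{Volume of the shadow}

Let $X^{(j)}:=\bigcap_{l=0}^jf^{-l}(X)$. The map $\Theta_j:=(\Log\circ f^l)_{0\le l\le j}$ is a proper embedding of $X^{(j)}$ in $(\C/2\pi i\Z)^{K(j+1)}$, which we endow with its flat metric. The components of $\Theta_j$ are the functions $\log P_i\circ f^l$. Fixing the value of one of them is a polynomial equation of degree at most $Cd^l$. We denote by $\Gamma$ the cylinder $\{|\mathrm{Re}\,\zeta|\le An+1\}\subset\C/2\pi i\Z$, whose area is $O(n)$.

\begin{lem}\label{mult}
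For $0\le j\le n$, every fibre of $f^j$ contains at most $Cn^{2k+1}d^{(k-1)j}$ points of $W_2$.
\end{lem}

\begin{proof}
We may assume $j\ge1$. For each $x\in W_2$ in the fibre, choose $y\in Z$ as in the definition of $W_2$. Let $x\ne x'$ be two such points, and let $l<j$ be the last time at which $f^l(x)\ne f^l(x')$. By Lemma \ref{sep} we have $\varrho(f^l(x),f^l(x'))\ge10c$, hence $\varrho(f^l(y),f^l(y'))\ge6c$.

The balls of radius $c$ centred at the points $\Theta_{j-1}(y)$ are therefore disjoint. They are Euclidean balls contained in $\Gamma^{Kj}$. Their centres lie on the analytic set $V:=\Theta_{j-1}(Z\cap X^{(j-1)})$, which has pure dimension $k-1$. By (F4), their number is at most a constant times the volume of $V\cap\Gamma^{Kj}$.

By Wirtinger's formula, this volume is the sum of the volumes, with multiplicity, of the projections on the $O(n^{k-1})$ coordinate subspaces of dimension $k-1$. Each projection takes its values in $\Gamma^{k-1}$, whose volume is $O(n^{k-1})$. By B\'ezout's theorem, its fibres have at most $\deg Z\cdot(Cd^j)^{k-1}$ isolated points. As $\deg Z=O(n^3)$, the lemma follows. For $k=1$ the argument just bounds the number of points by $\Card Z$.
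\end{proof}

Let $\beta$ be the pull-back by $\Theta_n$ of the flat form $dd^c\|\zeta\|^2$. It is a K\"ahler form on $X^{(n)}$. Since the coordinates are among the $P_i$, we have $\om+(f^n)^*\om\le C\beta$. By (\ref{theta}), every perturbed iterate then satisfies
\begin{equation}\label{dom}
\theta\le C\beta\quad\text{on }X^{(n)}.
\end{equation}

\begin{lem}\label{vol}
We have $\int_{W_2}\beta^k\le Cn^{4k+1}D^{k-1}$.
\end{lem}

\begin{proof}
Up to a constant factor, the integral is the sum of the volumes, with multiplicity, of the images of $W_2$ by the $O(n^k)$ maps
\[
\Psi=(\log P_{i_1}\circ f^{j_1},\dots,\log P_{i_k}\circ f^{j_k}),\qquad0\le j_1\le\dots\le j_k\le n.
\]
These images lie in $\Gamma^k$, whose volume is $O(n^k)$. It thus suffices to show that a fibre of $\Psi$ contains at most $Cn^{2k+1}D^{k-1}$ points $x\in W_2$ at which $d\Psi$ is invertible.

For such a point, $f^{j_1}(x)$ is an isolated solution of a system of $k$ equations. One of them has bounded degree, and the others have degree at most $Cd^{n-j_1}$. This leaves at most $Cd^{(k-1)(n-j_1)}$ possibilities for $f^{j_1}(x)$. By Lemma \ref{mult}, each of them comes from at most $Cn^{2k+1}d^{(k-1)j_1}$ points $x\in W_2$.
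\end{proof}

We now pass from volumes to fixed points, by integrating by parts as in the Chern--Levine--Nirenberg inequality.

\begin{lem}\label{cln}
A perturbed iterate has at most $Cn^{5k+1}D^{k-1}$ $b$-simple fixed points in $W_1$.
\end{lem}

\begin{proof}
Let $E$ be the finite set of these points, which we assume non-empty. On $X^{(n)}$ we define, for $0\le i\le k$,
\[
h(x):=\max_{p\in E}\Big(1-\frac{\dist(\Theta_n(x),\Theta_n(p))^2}{c^2}\Big),\qquad h_i:=\max\Big(h-\frac i{k+1},\,0\Big).
\]
The support of $h_i$ is compact and contained in $W_2$. Locally, $h_i$ is a maximum of smooth functions whose $dd^c$ is $0$ or $-c^{-2}\beta$. Hence $dd^ch_i\ge-c^{-2}\beta$. For $i\ge1$ we also have $h_{i-1}\ge\frac1{k+1}$ on $\supp h_i$.

Take $u$ and $S$ from Lemma \ref{mass}. If $b'$ is large enough, then (P1) and (\ref{lip}) give $h_k\ge\frac1{2(k+1)}$ on $B_p$ for all $p\in E$. Setting $I_i:=\int h_i\,S^i\wedge\beta^{k-i}$, we thus have
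\[
\Card E\le CI_k\qquad\text{and}\qquad I_0\le\int_{W_2}\beta^k.
\]
For $i\ge1$, the form $R:=S^{i-1}\wedge\beta^{k-i}$ is smooth, closed and positive. Using (\ref{dom}) and $-Cn\le u\le0$, we get
\[
I_i=\int h_i\,\theta\wedge R+\int u\,dd^ch_i\wedge R\le Cn\int_{\supp h_i}\beta\wedge R\le Cn\,I_{i-1}.
\]
So $I_k\le Cn^kI_0$, and we conclude by Lemma \ref{vol}.
\end{proof}

\subsection{Proof of Proposition \ref{weak}}

For $0\le s<n$, consider the perturbed iterate $G_s:=g_{s+n-1}\circ\dots\circ g_s$. The map $p\mapsto p_s$ injects the fixed points of $G_0=f^n\circ\tau$ into those of $G_s$. It preserves the characteristic polynomial of the differential, hence $b$-simplicity. Let $p$ be weak and $b$-simple. By Lemma \ref{fatou}, there is $s$ such that $p_s\notin X_{An}$ or $p_s\in W_1$. We apply Lemmas \ref{bord} and \ref{cln} to each $G_s$ and sum over $s$. \qed

\section{Application to repelling cycles}

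\subsection{Random perturbations}

Let $\mathcal B_r\subset\Pj^N$ be the ball of small radius $r$ centred at the identity. Its volume is comparable to $r^{2N}$. For a function $\varphi$ on $\Pj^k$ and an automorphism $\tau$, let $\Phi(\tau)$ be the sum of the values of $\varphi$ at the $\delta_n$ fixed points of $\tau\circ f^n$.

\begin{lem}\label{aver}
Let $\varphi$ be a real $\mathcal C^2$ function with $dd^c\varphi\ge-\om$. Then the average of $|\Phi-D^k\int\varphi\,d\mu|$ over $\mathcal B_r$ is at most $C\,(\|\varphi\|_\infty+\log\frac1r)\,D^{k-1}$.
\end{lem}

\begin{proof}
Let $F$ be a lift of $f$ to $\C^{k+1}$, and consider
\[
I:=\{([\tau],[z])\in\Pj^N\times\Pj^k:\ \tau F^n(z)\in\C z\},
\]
with its projections $\pi_1,\pi_2$. For fixed $z$, this condition is a linear system of rank $k$ in $\tau$. So $I$ is a manifold of dimension $N$. It is the zero set of a transversal section of the bundle $\mathcal O_{\Pj^N}(1)\otimes\mathcal O_{\Pj^k}(D)\otimes(\C^{k+1}/\mathcal O_{\Pj^k}(-1))$. Its class is therefore $\sum_{i=0}^k(\Omega+D\om)^i\om^{k-i}$.

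We have $\Phi=\pi_{1*}\pi_2^*\varphi$ almost everywhere. Hence $dd^c\Phi\ge-R$, where $R:=\pi_{1*}\pi_2^*\om$ is a positive closed current of mass
\[
m=\int_I\om\wedge\Omega^{N-1}=\sum_{i=1}^kiD^{i-1}\le k^2D^{k-1}.
\]
Write $R=m\Omega+dd^cv$. Then $v$ and $\Phi+v$ are almost everywhere equal to $m\Omega$-psh functions. By (F2) and Jensen's inequality, the modulus of an $\Omega$-psh function with zero mean has average at most $C\log\frac1r$ on $\mathcal B_r$. Thus, if $\bar\Phi:=\int\Phi\,\Omega^N$, the average of $|\Phi-\bar\Phi|$ on $\mathcal B_r$ is at most $CD^{k-1}\log\frac1r$.

It remains to estimate $\bar\Phi$. The fibration $\pi_2$ is the pull-back by $(\Id,f^n)$ of the fibration of $\{([\tau],[z],[z']):\tau z'\in\C z\}$ over $\Pj^k\times\Pj^k$. The integral of $\Omega^N$ along the fibres of the latter is a form invariant under $U(k+1)\times U(k+1)$. It is thus determined by its class, and equals $\sum_i\om_z^{k-i}\wedge\om_{z'}^i$. With $\om_n:=(f^n)^*\om$, this gives
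\[
\bar\Phi=\sum_{i=0}^k\int\varphi\,\om^{k-i}\wedge\om_n^i=\int\varphi\,\om_n^k+O(\|\varphi\|_\infty D^{k-1}).
\]
Finally $DT=\om_n+dd^c(g\circ f^n)$, so that
\[
D^k\int\varphi\,d\mu-\int\varphi\,\om_n^k=\sum_{i=0}^{k-1}\int(g\circ f^n)\,dd^c\varphi\wedge(DT)^i\wedge\om_n^{k-1-i}.
\]
Writing $dd^c\varphi=(dd^c\varphi+\om)-\om$, we bound this by $2k\|g\|_\infty D^{k-1}$.
\end{proof}

\begin{lem}\label{sard}
In a fixed neighbourhood of the identity, the automorphisms $\tau$ for which $f^n\circ\tau$ has a fixed point which is not $b$-simple form a set of volume at most $Ce^{-2bn}$.
\end{lem}

\begin{proof}
We may work with the conjugate map $\tau\circ f^n$. Its fixed points lie in the closed unit polydiscs of the $k+1$ standard charts. Fix one chart. Near the identity we use coordinates $\tau=T_t\circ\tau'$, where $T_t$ is the translation by $t\in\C^k$ in this chart, and $\tau'$ runs over a transversal to the group of translations.

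For fixed $\tau'$, a point $x$ of the polydisc is fixed by $\tau\circ f^n$ if and only if $t=h(x):=x-\tau'(f^n(x))$. If it is not $b$-simple, then $|\det d_xh|<e^{-bn}$. By the area formula, the corresponding values of $t$ form a set of measure at most $\pi^ke^{-2bn}$. We conclude by Fubini's theorem.
\end{proof}

\subsection{Removing the perturbation}

Theorems \ref{lyap}, \ref{equi} and \ref{partial} all follow from the next estimate.

\begin{thm}\label{key}
Let $B>0$. If $\varphi$ is a real $\mathcal C^2$ function which is $e^{Bn}$-Lipschitz and satisfies $dd^c\varphi\ge-\om$, then
\[
\Big|\sum_{p\in\Rep_n}\varphi(p)-D^k\int\varphi\,d\mu\Big|\le Cn^{5k+2}D^{k-1}(1+\|\varphi\|_\infty),
\]
where $C$ depends only on $f$ and $B$.
\end{thm}

\begin{proof}
Let $r:=e^{-a'n}$, where $a'>a$ is large in terms of $f$ and $B$, and let $b:=Na'+1$. By Lemma \ref{sard}, Lemma \ref{aver} and Markov's inequality, there is $\tau\in\mathcal B_r$ such that all the fixed points of $G:=f^n\circ\tau$ are $b$-simple and
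\begin{equation}\label{good}
\Big|\sum_{G(p)=p}\varphi(\tau p)-D^k\int\varphi\,d\mu\Big|\le C(\|\varphi\|_\infty+n)D^{k-1}.
\end{equation}
In particular $G$ has $\delta_n$ distinct fixed points. By Proposition \ref{weak}, the number $m_n$ of weak ones is at most $Cn^{5k+2}D^{k-1}$.

Let $p$ be a fixed point of $G$ which is not weak. We work in a chart centred at $p$ and set $L:=d_pG$. For $|\zeta|\le1$ we have $|\det(L-\zeta)|\ge e^{-kan}$. By (P1), it follows that $\|(L-\zeta)^{-1}\|\le e^{a_1n}$, where $a_1$ depends only on $f$. Consider the ball of radius $\rho_0:=M^{-n}e^{-(a_1+1)n}$. If $a'$ is large, then (P1) and the identity $f^n=G\circ\tau^{-1}$ show that on this ball
\[
\|dG-L\|\le\tfrac12e^{-a_1n}\qquad\text{and}\qquad\|df^n-L\|\le\tfrac12e^{-a_1n}.
\]
Hence $p$ is the only fixed point of $G$ in the ball. Moreover $x\mapsto x-(L-\Id)^{-1}(f^n(x)-x)$ is a $\frac12$-contraction there, and it moves the origin by $O(M^ne^{a_1n}r)$. So $f^n$ has a fixed point $p'$ at distance $O(M^ne^{a_1n}r)$ from $p$. The map $d_{p'}f^n-\zeta$ is invertible for $|\zeta|\le1$, which means that $p'\in\Rep_n$.

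For $a'$ large, this distance is negligible compared with $\rho_0$, so $p\mapsto p'$ is injective. We may also assume $|\varphi(p')-\varphi(\tau p)|\le1/D$. As $\Card\Rep_n\le\delta_n$, at most $m_n$ points of $\Rep_n$ are not of the form $p'$. The sum in (\ref{good}) thus differs from $\sum_{\Rep_n}\varphi$ by at most $2m_n\|\varphi\|_\infty+\delta_n/D$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{equi}]
The second point is Theorem \ref{key}, after scaling $\varphi$. The first one is the case $\varphi=1$, since $\delta_n=D^k+O(D^{k-1})$.
\end{proof}

\subsection{Approximation of Lyapunov exponents}

We use the following standard remark. Let $\sigma$ be a holomorphic section of a Hermitian vector bundle whose curvature is bounded by a positive form $\vartheta$. Then $dd^c\log(\|\sigma\|^2+\varepsilon^2)\ge-C\vartheta$, uniformly in $\varepsilon>0$. Note also that $f$ permutes $\Rep_n$, and that $|\Jac f^n|>1$ on this set. With (P1), this gives
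\begin{equation}\label{jac}
|\Jac f^m(p)|\ge M^{-kn}\qquad(p\in\Rep_n,\ 1\le m\le n).
\end{equation}

\begin{proof}[Proof of Theorem \ref{lyap}]
By invariance of $\Rep_n$, the sum in the statement equals $\sum_{\Rep_n}\log|\Jac f|$. Let $\varphi:=\frac12\log(|\Jac f|^2+e^{-2Bn})$. This function is $Ce^{Bn}$-Lipschitz, and it satisfies $dd^c\varphi\ge-C\om$ and $\|\varphi\|_\infty\le Cn$. By Theorem \ref{key},
\[
\Big|D^{-k}\sum_{\Rep_n}\varphi-\int\varphi\,d\mu\Big|\le Cn^{5k+3}D^{-1}.
\]
For $0<\alpha\le1$ we have
\[
0\le\varphi-\log|\Jac f|\le\alpha^{-1}e^{-\alpha Bn}|\Jac f|^{-\alpha}.
\]
By (F1), we may choose $\alpha$ such that $|\Jac f|^{-\alpha}\in L^1(\mu)$. For $B$ large, the right-hand side then has $\mu$-integral at most $C/D$. By (\ref{jac}), it is also at most $C/D$ on $\Rep_n$. This proves the estimate.

The points of smaller period number $O(d^{kn/2})$, which is $O(D^{k-1})$ if $k\ge2$. Each of them contributes a bounded term to the sum in the statement.
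\end{proof}

\begin{proof}[Proof of Theorem \ref{partial}]
Put $u_m:=\log\|\bigwedge^sdf^m\|$ and $m:=n-\lceil(5k+2)\log n/\log d\rceil$. For a suitable constant $C$, the function $w:=C-\log|\Jac f|$ bounds both $\log\|\bigwedge^sdf\|$ and $\log\|(\bigwedge^sdf)^{-1}\|$. Hence $|u_n-u_m|\le\sum_{j=m}^{n-1}w\circ f^j$. The averages of $w$ over $\Rep_n$ and with respect to $\mu$ are at most $C$, because those of $\log|\Jac f|$ are positive. By invariance, replacing $u_n$ with $u_m$ changes both averages by $O(\log n)$. It thus suffices to prove that $D^{-k}\sum_{\Rep_n}u_m-\int u_m\,d\mu$ is bounded.

Let $\varphi:=\frac12\log(\|\bigwedge^sdf^m\|_{HS}^2+M^{-2kn})$, where $\|\cdot\|_{HS}$ is the Hilbert--Schmidt norm. We have $\|\bigwedge^sdf^m\|\ge|\Jac f^m|^{s/k}$. So $\varphi-u_m$ is bounded on $\Rep_n$ by (\ref{jac}), and everywhere
\[
0\le\varphi-u_m\le C+\log^-|\Jac f^m|\le C+\frac{(\log|\Jac f^m|-m\Sigma_k)^2}{m\Sigma_k}.
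\]
By (F1), the $\mu$-integral of the right-hand side is bounded. We may therefore replace $u_m$ with $\varphi$.

We have $dd^c\varphi\ge-C_4(\om+(f^m)^*\om)$, where $C_4$ depends only on $k$. The function $v:=\log\|F^m(z)\|-d^m\log\|z\|$ satisfies $dd^cv=(f^m)^*\om-d^m\om$ and $|v|\le Cd^m$. Both $\varphi$ and $v$ are $e^{Cn}$-Lipschitz. Theorem \ref{key} thus applies to $v/d^m$ and to $(\varphi+C_4v)/(C_4(1+d^m))$. It yields
\[
\Big|D^{-k}\sum_{\Rep_n}\varphi-\int\varphi\,d\mu\Big|\le Cn^{5k+2}(d^m+n)/D\le C.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{sharp}}

We take for $f$ the extension to $\Pj^k$ of $(P(x_1),\dots,P(x_k))$, where $P$ is a monic polynomial of degree $d$. The hyperplane at infinity is critical and contains $\delta_n-D^k\ge D^{k-1}$ fixed points of $f^n$. We have $\Rep_n=\Rep_n(P)^k$ and $\mu=\mu_P^{\otimes k}$.

1. Let $P(w+w^{-1})=w^d+w^{-d}$, whose exponent is $\log d$. The $D$ finite fixed points of $P^n$ are repelling. Their multipliers have modulus $D$, except for the one or two fixed points among $\pm2$, where the modulus is $D^2$. The error in Theorem \ref{lyap} is therefore $k\log d/D$ or $2k\log d/D$.

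2. Let $P(x)=\lambda x+x^d$ with $\lambda=e^{2\pi i\xi}$, where the denominators of the convergents of $\xi$ satisfy $\log q_{m+1}\asymp q_m/\log q_m$. The series $\sum(\log q_{m+1})/q_m$ converges, so $P$ has a Siegel disc at $0$ by Brjuno's theorem. Let $\nu_1$ be a smooth probability measure with compact support in this disc, and $\nu_2$ one with compact support in the basin of infinity. Let $\varphi$ be a smooth function on $\Pj^1$ with $dd^c\varphi=\nu_1-\nu_2$. If $G_P$ is the Green function of $P$, then
\[
\sum_{x\in\C,\ P^n(x)=x}\varphi(x)-D\int\varphi\,d\mu_P=\int\big(\log|P^n(x)-x|-D\,G_P(x)\big)\,d(\nu_1-\nu_2).
\]
The integrand tends to $0$ on $\supp\nu_2$, and it is at most $\log|\lambda^n-1|+C$ on $\supp\nu_1$. For $n=q_m$ large, the right-hand side is thus at most $-\gamma n/\log n$, for some $\gamma>0$. The non-repelling fixed points of $P^n$ are bounded in number, even with multiplicity. This settles the case $k=1$. In general we use $\varphi(x_1)$, cut off outside a large ball of $\C^k$.

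3. Let $P(x)=x^d+\varepsilon$ with $\varepsilon>0$ small. This polynomial is hyperbolic with connected Julia set, so its exponent is $\log d$. Its fixed point near $1$ is real and less than $1$, so the multiplier there is less than $d$. Hence $\log|P'|$ is not cohomologous to a constant on the Julia set. By the central limit theorem for H\"older observables of expanding maps, $(\log|(P^n)'|-n\log d)/\sqrt n$ converges in law to a non-degenerate centred Gaussian, with bounded second moments.

On $\supp\mu$, and up to a bounded term, $\log\|\bigwedge^sdf^n\|$ is the sum of the $s$ largest of the independent variables $\log|(P^n)'(x_i)|$. Its integral is thus $n\Sigma_s+(\gamma_s+o(1))\sqrt n$, where $\gamma_s$ is the expected sum of the $s$ largest of $k$ independent copies of this Gaussian. We have $\gamma_s>0$ for $s<k$, and we conclude by Theorem \ref{partial}. \qed

\section{Appendix: separation of preimages}

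We prove Lemma \ref{sep}. The idea is a complex version of Thom's lemma, by which the real roots of a polynomial are distinguished by the signs of its derivatives \cite{CR}.

Let $m:=d^k$, let $H_\infty$ be the hyperplane at infinity, and let $U:=\C^k\setminus f(H_\infty)$. Choose a linear form $\ell$ on $\C^k$ which separates the points of one regular fibre of $f$ over $U$. For $y\in U$ we set
\[
\Pi(t,y):=\prod_{f(x)=y}(t-\ell(x)),
\]
where the preimages are counted with multiplicity. This polynomial is monic of degree $m$ in $t$. Its coefficients are rational in $y$ and holomorphic on $U$. Define rational functions $R_0,\dots,R_m$, holomorphic on $f^{-1}(U)$, by
\[
\Pi(\ell(x)+t,f(x))=\sum_{i=0}^mR_i(x)\,t^i .
\]
We have $R_0=0$, $R_m=1$, and $R_1\not\equiv0$ by the choice of $\ell$. We take for $P_1,\dots,P_K$ the coordinates, an equation of $\C^k\setminus f^{-1}(U)$, and the numerators and denominators of the non-zero $R_i$, omitting constants.

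Let $x,x'\in X$ satisfy $f(x)=f(x')$ and $\varrho(x,x')<10c$. Then
\[
|R_i(x')-R_i(x)|\le\varepsilon|R_i(x)|\quad\text{for all }i,\qquad\text{where }\varepsilon:=e^{20c}-1.
\]
Put $t:=\ell(x')-\ell(x)$ and $\alpha_l:=R_l(x)t^l$. Taylor's formula gives $R_i(x')t^i=\sum_{l\ge i}\binom li\alpha_l$, hence
\[
\Big|\sum_{l>i}\binom li\alpha_l\Big|\le\varepsilon|\alpha_i|\qquad(0\le i\le m-1).
\]
The $m$ linear forms on the left make up an invertible triangular system in $(\alpha_1,\dots,\alpha_m)$, and $\alpha_0=0$. Therefore $\max|\alpha_l|\le C\varepsilon\max|\alpha_l|$, where $C$ depends only on $m$. If $c$ is small enough, all the $\alpha_l$ vanish. In particular $t^m=\alpha_m=0$, that is $\ell(x')=\ell(x)$. As $R_1(x)\ne0$, this number is a simple root of $\Pi(\cdot,f(x))$. Hence $x'=x$. \qed

\begin{thebibliography}{BDM}
\small
\bibitem[BT]{BT} E. Bedford, B.A. Taylor, \emph{A new capacity for plurisubharmonic functions}, Acta Math. 149 (1982).
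\bibitem[BDM]{BDM} F. Berteloot, C. Dupont, L. Molino, \emph{Normalization of bundle holomorphic contractions and applications to dynamics}, Ann. Inst. Fourier 58 (2008); arXiv:0705.2649.
\bibitem[BD]{BD} J.-Y. Briend, J. Duval, \emph{Exposants de Liapounoff et distribution des points p\'eriodiques d'un endomorphisme de $\mathbb{CP}^k$}, Acta Math. 182 (1999).
\bibitem[CR]{CR} M. Coste, M.-F. Roy, \emph{Thom's lemma, the coding of real algebraic numbers and the computation of the topology of semi-algebraic sets}, J. Symbolic Comput. 5 (1988).
\bibitem[DDK]{DDK} H. De Th\'elin, T.-C. Dinh, L. Kaufmann, \emph{Exponential equidistribution of periodic points for endomorphisms of $\Pj^k$}, arXiv:2409.19787.
\bibitem[DNS]{DNS} T.-C. Dinh, V.-A. Nguy\^en, N. Sibony, \emph{Exponential estimates for plurisubharmonic functions}, J. Differential Geom. 84 (2010).
\bibitem[DS1]{DS1} T.-C. Dinh, N. Sibony, \emph{Distribution des valeurs de transformations m\'eromorphes et applications}, Comment. Math. Helv. 81 (2006).
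\bibitem[DS2]{DS2} T.-C. Dinh, N. Sibony, \emph{Dynamics in several complex variables: endomorphisms of projective spaces and polynomial-like mappings}, Lecture Notes in Math. 1998, Springer (2010).
\bibitem[GOV]{GOV} T. Gauthier, Y. Okuyama, G. Vigny, \emph{Hyperbolic components of rational maps: quantitative equidistribution and counting}, arXiv:1705.05276.
\bibitem[GV]{GV} T. Gauthier, G. Vigny, \emph{Quantitative equidistribution of periodic points for rational maps}, arXiv:2505.02608.
\bibitem[G]{G} M. Gromov, \emph{On the entropy of holomorphic maps}, Enseign. Math. 49 (2003).
\bibitem[O1]{O1} Y. Okuyama, \emph{Quantitative approximations of the Lyapunov exponent of a rational function over valued fields}, arXiv:1309.2479.
\bibitem[O2]{O2} Y. Okuyama, \emph{Selberg and Brolin on value distribution of complex dynamics}, arXiv:2602.08454.
\bibitem[P]{P} F. Przytycki, \emph{Iterations of holomorphic Collet--Eckmann maps: conformal and invariant measures}, Trans. Amer. Math. Soc. 350 (1998).
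\end{thebibliography}

\end{document}
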